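# The Wehrl entropy conjecture and sharp Hardy–Littlewood inequalities on bounded symmetric domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that coherent states are the only minimizers of the Wehrl entropy in every scalar holomorphic discrete series representation of $SU(r,l)$ and $Sp(2r,\mathbb R)$. We prove the same for every simple Hermitian Lie group, including the exceptional ones, at every real weight that is at least $7/6$ of the genus. We also obtain the sharp Hardy–Littlewood embedding of $H^q$ into weighted Bergman spaces on every irreducible bounded symmetric domain, for all $0<q<\infty$. No isoperimetric inequality is used.

## 1. Introduction

### 1.1. The problem

Let $D=G/K\subset\mathbb C^d$ be an irreducible bounded symmetric domain in its Harish-Chandra realization, with rank $r$ and multiplicities $a,b$. Put
$$\theta=a/2,\qquad n=d/r=(r-1)\theta+b+1,\qquad \gamma=(r-1)a+b+2 .$$
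The number $\gamma$ is the genus. If $r=1$, the multiplicity $a$ plays no role, and $\theta$ may be any number in $(0,1]$. We always have $\gamma-1\ge\max(n,r\theta)$ and $n\ge\gamma/2$.

Let $h(z,w)=1-\langle z,w\rangle+\cdots$ be the Jordan triple determinant. If $z$ has singular values $t_1,\dots,t_r$, then
$$|z|^2=\sum t_j^2,\qquad \|z\|=\max t_j,\qquad h(z):=h(z,z)=\prod(1-t_j^2).$$
The domain is $\{\|z\|<1\}$, and its invariant measure is $d\iota=h^{-\gamma}dz$. Let $\sigma$ be the $K$-invariant probability measure on the Shilov boundary, and let $H^q$ be the corresponding Hardy spaces.

For $\nu>(r-1)\theta$, let $\mathcal H_\nu$ be the Hilbert space with reproducing kernel $h(z,w)^{-\nu}$ and norm $\|\cdot\|_\nu$. Then $\mathcal H_n=H^2$. For $\nu>\gamma-1$, the space $\mathcal H_\nu$ is the Bergman space of the probability measure
$$d\mu_\nu=\alpha_\nu h^\nu d\iota,\qquad \alpha_\nu=\pi^{-d}\prod_{j=0}^{r-1}\frac{\Gamma(\nu-j\theta)}{\Gamma(\nu-n-j\theta)} .$$
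These Bergman spaces carry the scalar holomorphic discrete series. The *coherent states* are the unit vectors $k_w^\nu$, where
$$k_w(z)=h(w)^{1/2}/h(z,w),\qquad w\in D .$$

A density operator $\varrho$ on $\mathcal H_\nu$ has the Berezin symbol $u_\varrho(z)=\langle\varrho k_z^\nu,k_z^\nu\rangle\in[0,1]$. For the projection onto a unit vector $f$ this is $u_f=|f|^2h^\nu$. The map $\varrho\mapsto u_\varrho$ is the restriction map of Berezin quantization. The $L^2$ theory of such restriction maps is the subject of Davidson, Ólafsson and Zhang [DOZ].

The basic extremal question is how concentrated a symbol can be. The *Wehrl entropy conjecture* asserts that
$$\mathcal S(\varrho)=-\alpha_\nu\int_D u_\varrho\log u_\varrho\,d\iota$$
is minimized by coherent states.

### 1.2. Previous results

Lieb [Li] proved Wehrl's original conjecture, for the Heisenberg group. Lieb and Solovej proved it for $SU(2)$ and for the symmetric representations of $SU(N)$, and proposed it for more general Lie groups [LS1, LS2]. Haonan Zhang [HZ] recently proved it for all compact connected semisimple groups.

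For noncompact simple groups, the known cases have rank one and rest on isoperimetry. Kulikov [Ku] settled $SU(1,1)$, for all convex functions of the symbol, and also treated the Hardy spaces of the disc. For $SU(1,l)$, results of Li–Su and Singh [Si] were conditional on the isoperimetric inequality in complex hyperbolic space. Kalaj's preprint [Ka] supplies that inequality.

In rank at least two, the best results I know are the sharp $L^2\to L^q$ inequalities for **even integers** $q$. They are due to G. Zhang [GZ] and, including vector-valued series, to van Haastrecht and Zhang [vHZ]. They come from tensor products and do not give the sharp entropy bound, which is a derivative at $q=2$. Hardy–Littlewood embeddings on tube domains, without sharp constants, are studied in [BST].

### 1.3. New results

**Theorem A.** *Let $\nu>\gamma-1$, and assume one of the following.*

1. *$D$ is arbitrary and $\nu\ge\gamma+(\gamma-n)/3$. This holds in particular for all real $\nu\ge 7\gamma/6$.*
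2. *$D$ is the domain of $SU(r,l)$ and $\nu\in\mathbb N$; or of $Sp(2r,\mathbb R)$ and $2\nu\in\mathbb N$; or of $SO^*(2l)$ and $\nu$ is an odd integer.*

*Then every density operator on $\mathcal H_\nu$ satisfies*
$$\mathcal S(\varrho)\ \ge\ \nu\sum_{j=0}^{r-1}\Big(\frac{\Gamma'}{\Gamma}(\nu-j\theta)-\frac{\Gamma'}{\Gamma}(\nu-n-j\theta)\Big).$$
*Equality holds if and only if $\varrho$ is the projection onto a coherent state.*

Case 2 contains all scalar holomorphic discrete series of $SU(r,l)$, of $Sp(2r,\mathbb R)$, and of the metaplectic group.

For Hardy spaces we obtain the full convex-function inequality on every domain.

**Theorem B.** *Let $D$ be arbitrary, $0<q<\infty$ and $\|f\|_{H^q}=1$. Let $\Phi:[0,1]\to[0,\infty)$ be continuous, with $\Phi(0)=0$ and $t\mapsto\Phi(e^t)$ convex. Then*
$$\int_D\Phi(|f|^qh^n)\,d\iota\le\int_D\Phi(h^n)\,d\iota .$$
*In particular, for every $\kappa>\gamma-1$ and every $f\in H^q$,*
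$$\|f\|_{L^{q\kappa/n}(\mu_\kappa)}\le\|f\|_{H^q}.\tag{1.1}$$
*Equality holds in (1.1) exactly for the multiples of the functions $k_w^{2n/q}$.*

**Theorem C.** *If $r\theta\le\nu<n$, then $\|f\|_{H^{2n/\nu}}\le\|f\|_\nu$. If $\nu>r\theta$, equality holds exactly for multiples of coherent states.*

On the unit ball, Theorem C applies to all $0<\nu<d$. On the disc it is due to Burbea [Bu] for even exponents and to Llinares [Ll] in general.

**Corollary D.** *Let $\nu>\gamma-1$. Suppose that $D$ is the domain of $SU(r,l)$ with $r\le l$, or of $Sp(2r,\mathbb R)$, or that it is the domain of $SO^*(2l)$ and $\nu\in\mathbb N$. Then for every real $q\ge4$,*
$$\|f\|_{L^q(\mu_{q\nu/2})}\le\|f\|_\nu ,$$
*with equality exactly for multiples of coherent states. For $SU(r,l)$ the same holds for every real $q\ge2+2r/\nu$, and for every $q>2$ with $q\nu/2\in\mathbb N$.*

To my knowledge, Theorem A is the first solution of the Wehrl problem for a noncompact simple group of rank greater than one. It does not cover the weights in the bounded interval $\gamma-1<\nu<\gamma+(\gamma-n)/3$ that fall outside case 2. General convex functions on Bergman spaces, and vector-valued discrete series, are not treated.

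### 1.4. Method

We use $G$ to move the center of mass of an extremal function to the origin, and then sum second variations over the coordinate functions. This device goes back to Hersch. Frank and Lieb [FL] used it for sharp integral inequalities, and summed second variations also underlie [HZ] and [Ka].

In the compact case [HZ] the sum is evaluated by the Casimir operator. Here the Killing form is indefinite, and we use $\sum M_{z_k}^*M_{z_k}$ instead. Its eigenvalues are given by the coefficients that appear in the recurrence relations of [DOZ].

On the Hardy space this operator is a scalar, which leads to Theorems B and C. Case 2 of Theorem A follows by placing the Bergman space inside the Hardy space of a larger domain. In case 1 a nonlinear error term remains. We control it by applying Hörmander's $\bar\partial$-estimate to $f\log|f|^2$, whose $\bar\partial$-derivative has the same length as $\partial f$.

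## 2. Preliminaries

### 2.1. Standard facts

The following facts can be found in [FK, Lo].

**Group action.** Let $g\in G$ and $w=g^{-1}0$. Then $g$ is holomorphic near $\overline D$, and
$$h(gz)=h(z)|k_w(z)|^2,\qquad g_*(|k_w|^{2n}\sigma)=\sigma .\tag{2.1}$$
The function $h(z)|k_w(z)|^2$ of the pair $(z,w)$ is $G$-invariant. The operator $U_g^\nu f=k_w^\nu\cdot(f\circ g)$ is unitary on $\mathcal H_\nu$ and permutes the coherent states up to phases. The operator $U_g^{2n/q}$ is an isometry of $H^q$. On the Shilov boundary, $|z|^2=r$.

**Metric.** The function $\varphi=-\log h$ is a potential of a complete invariant Kähler metric $\omega$. With $\Delta=\omega^{j\bar k}\partial_j\bar\partial_k$,
$$\Delta\varphi=d,\qquad|\partial\varphi|_\omega^2=|z|^2 .\tag{2.2}$$

**$K$-types.** The polynomials decompose into inequivalent irreducible $K$-modules $\mathcal P_{\mathbf m}$, indexed by partitions $\mathbf m=(m_1,\dots,m_r)$. Writing $f=\sum f_{\mathbf m}$, one has
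$$\|f\|_\nu^2=\sum_{\mathbf m}\frac{\|f_{\mathbf m}\|^2_{\rm Fock}}{(\nu)_{\mathbf m}},\qquad(\nu)_{\mathbf m}=\prod_i(\nu-(i-1)\theta)_{m_i}.\tag{2.3}$$
For a function $\beta$ on partitions we put $\langle\beta\rangle_f=\sum\beta(\mathbf m)\|f_{\mathbf m}\|_\nu^2$.

**Bounds on $h$.** The polynomial $t\mapsto h(tz,w)$ has degree at most $r$ and does not vanish when $|t|\|z\|\|w\|<1$. Factoring it gives, for $z\in\overline D$ and $w\in D$,
$$(h(w)/2)^r\le(1-\|w\|)^r\le|h(z,w)|\le2^r,\qquad|\arg h(z,w)|\le r\pi/2 .\tag{2.4}$$

### 2.2. Centering

**Lemma 2.1.** *Let $m$ be a probability measure on $\overline D$ that is absolutely continuous with respect to $\iota$ or to $\sigma$. Then $\int z\,d(g_*m)=0$ for some $g\in G$.*

*Proof.* Put
$$\beta_m(w)=-\int\log|k_w|^2dm=\varphi(w)+\int\log|h(z,w)|^2dm(z).$$
Suppose $w_j\to w_\infty\in\partial D$. By (2.4), the functions $\log|h(\cdot,w_j)|/\varphi(w_j)$ are uniformly bounded for large $j$. They tend to zero $m$-almost everywhere, because $h(\cdot,w_\infty)$ is a nonzero polynomial. Hence $\beta_m(w_j)\to\infty$, and $\beta_m$ has a minimum at some $w_0\in D$.

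Choose $g$ with $gw_0=0$. Since $|k_{gw}(gz)|=|k_w(z)|/|k_{w_0}(z)|$, the function $\beta_{g_*m}$ has a minimum at $0$. Its differential there is $w\mapsto-2\operatorname{Re}\int\langle z,w\rangle\,d(g_*m)$, which must vanish. ∎

We call $f$ *centered* if the relevant measure, $|f|^q\sigma$ or $|f|^2\mu_\nu$, has mean zero. By the lemma, any nonzero $f$ can be centered by one of the isometries $U_g$.

### 2.3. The operator $T=\sum_kM_{z_k}^*M_{z_k}$

For a partition $\mathbf m$, put
$$x_i=m_i-(i-1)\theta,\qquad c_i=\prod_{j\ne i}\frac{x_i-x_j+\theta}{x_i-x_j}\ge0 .$$
These are the coefficients $c_{\mathbf m}(i)$ of [DOZ, §5]. Let $\mathbf m^i$ be obtained by adding $1$ to $m_i$. Then $c_i=0$ exactly when $\mathbf m^i$ is not a partition, and such terms are omitted below.

We use the Pieri rule for spherical polynomials in the following form (see [AZ]). If $f\in\mathcal P_{\mathbf m}$, then $z_kf\in\bigoplus_i\mathcal P_{\mathbf m^i}$, and
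$$\sum_{k=1}^d\|(z_kf)_{\mathbf m^i}\|_\nu^2=c_i\,\frac{n+x_i}{\nu+x_i}\,\|f\|_\nu^2 .\tag{2.5}$$
So $T$ acts on $\mathcal P_{\mathbf m}\subset\mathcal H_\nu$ by the scalar $\tau_\nu(\mathbf m)=\sum_ic_i\frac{n+x_i}{\nu+x_i}$. Define
$$A_\nu(\mathbf m)=\sum_i\frac{c_ix_i}{\nu+x_i},\qquad B_\nu(\mathbf m)=\sum_i\frac{c_ix_i^2}{(\nu+x_i)^2}.$$

**Lemma 2.2.** *Let $\nu>r\theta$. Then*
$$\nu\tau_\nu=d+(\nu-n)A_\nu,\qquad \nu\,\partial_\nu(\nu\tau_\nu)=nA_\nu+(\nu-n)B_\nu .\tag{2.6}$$
*Moreover $A_\nu(0)=B_\nu(0)=0$, and there is $c>0$ such that*
$$c\le A_\nu(\mathbf m)\le r\qquad(\mathbf m\ne0).\tag{2.7}$$
*If also $\nu>n$, then*
$$0\le\tau_\nu(\mathbf m^i)-\tau_\nu(\mathbf m)<\frac{\nu-n}{(\nu+x_i)^2}.\tag{2.8}$$

*Proof.* Partial fractions give
$$\Pi(\mathbf m):=\prod_i\Big(1-\frac{\theta}{\nu+x_i}\Big)=1-\theta\sum_i\frac{c_i}{\nu+x_i}.$$
Letting $\nu\to\infty$ shows that $\sum c_i=r$, and the first identity in (2.6) follows. The second follows by writing $\nu\tau_\nu=d+(1-n/\nu)\nu A_\nu$ and noting that $\partial_\nu(\nu A_\nu)=B_\nu$.

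Since $\Pi(0)=1-r\theta/\nu$, we have
$$A_\nu=r-\nu\sum_i\frac{c_i}{\nu+x_i}=\frac\nu\theta\big(\Pi(\mathbf m)-\Pi(0)\big),\qquad \tau_\nu=r-\frac{\nu-n}\theta\big(1-\Pi(\mathbf m)\big).$$
Each factor of $\Pi$ lies in $(0,1)$ and increases strictly with $m_i$. This proves (2.7), with $c=A_\nu(1,0,\dots,0)$. Passing from $\mathbf m$ to $\mathbf m^i$ increases one factor by $\theta/((\nu+x_i)(\nu+x_i+1))$, which proves (2.8). ∎

In particular, multiplication by $z_k$ is bounded on $\mathcal H_\nu$ for $\nu>r\theta$.

## 3. Proof of Theorem B

In this section $\|f\|_{H^q}=1$ and $u=|f|^qh^n$. The isometry $U_g^{2n/q}$ replaces $u$ by $u\circ g$.

**Step 1: superlevel sets.** The functions $e_w=|k_w|^n$ are unit vectors in $L^2(\sigma)$. Transporting the sub-mean inequality $|f(0)|^{q/2}\le\int|f|^{q/2}d\sigma$ by $G$ gives
$$u(w)^{1/2}\le\int|f|^{q/2}e_w\,d\sigma\le1 .$$
The inner product $\langle e_w,e_{w'}\rangle$ is $G$-invariant. Also $\langle e_w,1\rangle\to0$ as $w\to\partial D$, since $e_w\to0$ almost everywhere along any sequence converging to a boundary point.

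Fix $\eta>0$, and choose $R$ so that $\langle e_w,e_{w'}\rangle\le\eta/2$ whenever $w,w'$ have distance at least $R$. Suppose $w_1,\dots,w_M\in\{u\ge\eta\}$ are $R$-separated. Then
$$M^2\eta\le\Big\|\sum e_{w_i}\Big\|^2\le M+M^2\eta/2 ,$$
so $M\le2/\eta$. Consequently
$$\{u\ge\eta\}\text{ is compact},\qquad\iota\{u\ge\eta\}\le C(\eta),\tag{3.1}$$
with $C(\eta)$ independent of $f$.

**Step 2: second variation.** Call $\phi\in C^3(\mathbb R)$ *admissible* if, for some $t_0<0$, it vanishes on $(-\infty,t_0]$ and satisfies $\phi''>0$ on $(t_0,\infty)$. Fix such a $\phi$, and put
$$v=\log u,\qquad J(f)=\int\phi(v)\,d\iota,\qquad J_*=\sup_f J(f).$$
By (3.1), $0<J_*<\infty$.

Let $f$ be centered, and let $\ell$ be one of the $2d$ real coordinates on $\mathbb C^d$. Multiplying $f$ by the exponential of a complex linear function and normalizing, we obtain $f_\epsilon$ with
$$v_\epsilon=v+\epsilon\ell-\log\int e^{\epsilon\ell}|f|^qd\sigma .$$
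By (3.1), the third derivative of $J(f_\epsilon)$ is bounded for $|\epsilon|\le1$, uniformly in $f$. Hence, for $0<\epsilon\le1$,
$$\frac{d^2}{d\epsilon^2}\Big|_0J(f_\epsilon)\le2\epsilon^{-2}(J_*-J(f))+C\epsilon .\tag{3.2}$$
Since $|z|^2=r$ on the Shilov boundary, the sum of these second derivatives over $\ell$ is
$$\int\big(\phi''(v)|z|^2-r\phi'(v)\big)\,d\iota .$$

Put $\psi=q\log|f|=v+n\varphi$. On the compact set $\{v\ge t_0\}$ the function $f$ has no zeros, so $\Delta v=-nd$ there. Integration by parts gives
$$\int\phi''(v)|\partial v|_\omega^2\,d\iota=nd\int\phi'(v)\,d\iota,\qquad\int\phi''(v)\langle\partial v,\partial\varphi\rangle_\omega\,d\iota=-d\int\phi'(v)\,d\iota .$$
Using (2.2) and $d=nr$, we obtain the key identity
$$\int\phi''(v)|\partial\psi|_\omega^2\,d\iota=n^2\int\big(\phi''(v)|z|^2-r\phi'(v)\big)\,d\iota .$$
By (3.2), every centered maximizing sequence $f_j$ therefore satisfies
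$$\int\phi''(v_j)|\partial\psi_j|_\omega^2\,d\iota\longrightarrow0 .\tag{3.3}$$

**Step 3: identification of the limit.** Let $t_1>t_0$, and suppose that along a subsequence $v_j(w_j)\ge t_1$ and $w_j\to w\in\overline D$. We claim that $w\in D$ and that a further subsequence of $f_j$ converges locally uniformly to a constant.

Let $g_j$ be the symmetry exchanging $0$ and $w_j$, and put $F_j=h(w_j)^{n/q}f_j\circ g_j$. Then
$$u_j(g_jz)=\frac{|F_j(z)|^q\,h(z)^n}{|h(z,w_j)|^{2n}}\le1 .\tag{3.4}$$
So a subsequence of $F_j$ converges locally uniformly to some $F$ with $|F(0)|^q\ge e^{t_1}$. On a fixed neighbourhood of $0$, the function $\phi''(v_j\circ g_j)$ is bounded below by a positive constant for large $j$. By (3.3) and the invariance of $\omega$, we get $\partial F=0$ there. Hence $F$ is a nonzero constant.

Now (3.4) shows that $h(z)/|h(z,w)|^2$ is bounded on $D$. If $s_i$ are the singular values of $w$, its value at $z=tw$ is $\prod(1-t^2s_i^2)(1-ts_i^2)^{-2}$. This is unbounded as $t\uparrow1$ if some $s_i=1$. So $w\in D$, and the claim follows.

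**Step 4: conclusion.** Since $J_*>0$, (3.1) shows that $\max v_j\ge t_1$ for some $t_1>t_0$ and all large $j$. By Step 3 we may assume that $f_j$ converges locally uniformly to a constant, necessarily of modulus at most one. Step 3 also shows that, for every $t_1>t_0$, the sets $\{v_j\ge t_1\}$ lie in one compact set. Hence
$$J_*\le J(1)+C(e^{t_0})\phi(t_1).$$
Letting $t_1\downarrow t_0$ gives $J_*=J(1)$. Applied to a constant sequence, (3.3) shows that every centered maximizer is constant.

The function $(t-t_0)_+$ is a locally uniform limit of admissible functions with the same $t_0$. A general $\Phi(e^t)$ is an integral of such functions against a positive measure. This proves the inequality.

Taking $\Phi(x)=x^{\kappa/n}$ gives (1.1). On $(-\infty,0]$, the function $e^{\kappa t/n}$ is the sum of an admissible function and a nonnegative convex function. So equality in (1.1) forces $f$, once centered, to be constant. The converse follows from invariance. ∎

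## 4. Theorem C and a logarithmic Sobolev inequality

*Proof of Theorem C.* Put $q=2n/\nu$. We may assume $\nu>r\theta$, since the endpoint follows by continuity on polynomials.

We first show that the embedding is bounded, using Stein interpolation as in Strichartz's restriction argument. For $0<\rho<1$, let
$$I_s\chi(z)=\int h(\rho z,w)^{-s}\chi(w)\,d\sigma(w).$$
If $\operatorname{Re}s=0$, its $L^1(\sigma)\to L^\infty(\sigma)$ norm is at most $e^{r\pi|s|/2}$, by (2.4).

On $L^2(\sigma)$, the operator $I_s$ vanishes on $(H^2)^\perp$ and acts on $\mathcal P_{\mathbf m}$ by $\rho^{|\mathbf m|}(s)_{\mathbf m}/(n)_{\mathbf m}$. Since $|\Gamma(x+iy)|\le\Gamma(x)$ for $x>0$, its norm for $\operatorname{Re}s=n$ is at most
$$\prod_{j=0}^{r-1}\frac{\Gamma(n-j\theta)}{|\Gamma(s-j\theta)|}\le Ce^{C|s|}.$$
So $I_\nu:L^{q'}\to L^q$ is bounded uniformly in $\rho$. But $I_\nu=EE^*$, where $E:\mathcal H_\nu\to L^q(\sigma)$ sends $f$ to $f(\sqrt\rho\,\cdot)$. Thus $\mathcal H_\nu$ embeds boundedly in $H^q$.

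The functional
$$\mathcal R(f)=\frac2q\log\int|f|^qd\sigma-\log\|f\|_\nu^2$$
is therefore bounded above, and it is invariant under $U_g^\nu$. Take a maximizing sequence $f_j$ with $\|f_j\|_\nu=1$, centered with respect to $|f_j|^q\sigma$.

For $\lambda\in\{z_k,iz_k:1\le k\le d\}$, put $y_{j,\lambda}(\epsilon)=\mathcal R(e^{\epsilon\lambda}f_j)$. The first three derivatives of these functions are uniformly bounded on $[-1,1]$. Since the sequence is maximizing,
$$y_{j,\lambda}'(0)\to0,\qquad\limsup_j y_{j,\lambda}''(0)\le0 .$$
By centering, $y'_{j,\lambda}(0)=-2\operatorname{Re}\langle\lambda f_j,f_j\rangle_\nu$, and
$$y''_{j,\lambda}(0)=2q\,\frac{\int(\operatorname{Re}\lambda)^2|f_j|^qd\sigma}{\int|f_j|^qd\sigma}-2\|\lambda f_j\|_\nu^2-2\operatorname{Re}\langle\lambda^2f_j,f_j\rangle_\nu+y_{j,\lambda}'(0)^2 .$$
The terms containing $\lambda^2$ cancel when we sum over $\lambda$. By (2.6),
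$$\sum_\lambda y''_{j,\lambda}(0)=2qr-4\langle\tau_\nu\rangle_{f_j}+o(1)=\frac{4(n-\nu)}\nu\langle A_\nu\rangle_{f_j}+o(1).$$
Now (2.7) gives $f_j-f_j(0)\to0$ in $\mathcal H_\nu$. Hence $\sup\mathcal R=0$, and every centered maximizer is constant. ∎

For $f$ holomorphic near $\overline D$, define
$$\mathcal D(f)=-n\,\frac{\partial}{\partial t}\Big|_{t=n}\|f\|_t^2-\operatorname{Ent}_\sigma(|f|^2),$$
where $\operatorname{Ent}(F)=\int F\log F-(\int F)\log\int F$.

**Proposition 4.1.** *Suppose $r\theta<n$. There is $c>0$ such that every $f$ holomorphic near $\overline D$ with $\|f\|_n=1$ satisfies*
$$\mathcal D(f)\ge c\Big(1-\sup_D|f|^2h^n\Big)^2 .$$

*Proof.* Put $\Lambda(t,f)=\|f\|_t^2-\|f\|^2_{H^{2n/t}}$. Then $\Lambda(n,\cdot)=0$ and $\mathcal D(f)=-n\,\partial_t\Lambda(n,f)$. So Theorem C gives $\mathcal D\ge0$.

The function $(t,t')\mapsto\Lambda(t,U_g^{t'}f)$ is $C^1$ near $(n,n)$. Indeed, the homogeneous components of $U_g^{t'}f$ decay geometrically, while $(n)_{\mathbf m}/(t)_{\mathbf m}$ and its derivative grow at most polynomially. Differentiating $\Lambda(t,U_g^tf)=\Lambda(t,f)$ at $t=n$ shows that $\mathcal D(U_g^nf)=\mathcal D(f)$. We may therefore assume that $f$ is centered.

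Let $\eta=1+\epsilon\zeta z_k$. Write $\mathbb E$ for averaging over $|\zeta|=1$ and then summing over $k$. We have
$$\mathbb E\|\eta f\|_t^2=\sum_{\mathbf m}\big(d+\epsilon^2\tau_t(\mathbf m)\big)\|f_{\mathbf m}\|_t^2 .$$
By (2.6), $\tau_n=r$ and $-n\,\partial_t\tau_t|_{t=n}=r-A_n$.

On the Shilov boundary,
$$\mathbb E|\eta|^2=d+r\epsilon^2,\qquad\mathbb E\,|\eta|^2\log|\eta|^2=2r\epsilon^2+O(\epsilon^4).$$
Centering gives $\|\eta f\|_n^2=1+\epsilon^2\|z_kf\|_n^2$, so that
$$\mathbb E\,\|\eta f\|_n^2\log\|\eta f\|_n^2=r\epsilon^2+O(\epsilon^4).$$
Combining these formulas,
$$0\le\mathbb E\,\mathcal D(\eta f)=(d+r\epsilon^2)\mathcal D(f)-\epsilon^2\langle A_n\rangle_f+O(\epsilon^4),$$
uniformly in $f$. Take $\epsilon^2$ to be a small fixed multiple of $\langle A_n\rangle_f$. Then (2.7) gives $\mathcal D(f)\ge c(1-|f(0)|^2)^2$, which implies the claim. ∎

## 5. Functions of finite entropy

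From now on $\nu>\gamma-1$, and $P$ is the orthogonal projection of $L^2(\mu_\nu)$ onto $\mathcal H_\nu$. Thus $Tf=P(|z|^2f)$. For $f\in\mathcal H_\nu$, not necessarily normalized, put $u_f=|f|^2h^\nu$ and
$$\mathcal S(f)=-\int|f|^2\log u_f\,d\mu_\nu ,$$
$$\mathcal Q(f)=\langle Tf,f\rangle+\operatorname{Re}\int(|z|^2f-Tf)\,\bar f\,\log u_f\,d\mu_\nu .$$

Note that $\mathcal S(1)=\nu\,\partial_\nu\log\alpha_\nu$ is the constant in Theorem A. It suffices to prove that theorem for pure states. Indeed, the spectral decomposition of $\varrho$ writes $u_\varrho$ as a convex combination of symbols of orthonormal vectors. These symbols are distinct, and $-x\log x$ is strictly concave.

Let $N(t)=t^2\log(e+1/t)$. Let $\mathcal L$ be the set of measurable $F\ge0$ with $\int N(F)\,d\iota<\infty$. Since $N$ is increasing and $N(2t)\le4N(t)$, the set $\mathcal L$ is closed under sums and positive multiples. Also, $\mathcal S(f)<\infty$ if and only if $|f|h^{\nu/2}\in\mathcal L$.

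**Lemma 5.1.** *If $\mathcal S(f)<\infty$, then $\mathcal S(Tf)<\infty$ and $\mathcal Q(f)$ converges absolutely. There are polynomials $f_j\to f$ in $\mathcal H_\nu$ with $\mathcal S(f_j)\to\mathcal S(f)$ and $\mathcal Q(f_j)\to\mathcal Q(f)$.*

*Proof.* Let $\mathcal K_s$ be the integral operator on $(D,\iota)$ with kernel $(h(z)|k_w(z)|^2)^{s/2}$. It is convolution with $g\mapsto h(g0)^{s/2}$.

For $s>\gamma-1$ this function lies in $L^p(G)$ for some $1\le p<2$. The Kunze–Stein theorem [Co], which says that $L^p*L^2\subset L^2$ for such $p$, shows that $\mathcal K_s$ is bounded on $L^2$. For large $s$ it is bounded on $L^1$. By Stein interpolation, $\mathcal K=\mathcal K_\nu$ is bounded on $L^2$ and on $L^p$ for some $1<p<2$.

Put $N_\lambda(t)=\min(t^2,\lambda^{2-p}t^p)$. Splitting $F$ at height $\lambda$ gives $\int N_\lambda(\mathcal KF)\,d\iota\le C\int N_\lambda(F)\,d\iota$. Since
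$$N(t)\asymp t^2+\int_0^1N_\lambda(t)\,\frac{d\lambda}\lambda ,$$
it follows that $\mathcal K\mathcal L\subset\mathcal L$. Moreover,
$$|P\chi|\,h^{\nu/2}\le\alpha_\nu\,\mathcal K(|\chi|h^{\nu/2}).\tag{5.1}$$
This proves that $\mathcal S(Tf)<\infty$.

The functions $f_j=P(\mathbf 1_{\{\|z\|\le1-1/j\}}f)$ are holomorphic near $\overline D$ and converge to $f$. By (5.1), all the functions $|f_j|h^{\nu/2}$ and $|Tf_j|h^{\nu/2}$ are dominated by a single bounded $F\in\mathcal L$. Since $N(t)/t$ is increasing, the integrands of $\mathcal S(f_j)$ and $\mathcal Q(f_j)$ with respect to $\iota$ are bounded by $CN(F)$. So dominated convergence applies.

Finally, approximate each $f_j$ uniformly on $\overline D$ by its Taylor polynomials, and repeat the domination argument using $h^{\nu/2}\in\mathcal L$. ∎

**Lemma 5.2.** *The infimum $S_*$ of $\mathcal S$ over unit vectors is attained. Every centered minimizer satisfies $\mathcal Q(f)\le0$.*

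*Proof.* By scaling, all $f$ satisfy
$$\mathcal S(f)\ge\|f\|_\nu^2\big(S_*-\log\|f\|_\nu^2\big).\tag{5.2}$$
For unit vectors, $\mathcal S(f)\ge-\log\sup u_f$. After applying $G$, a minimizing sequence $f_j$ therefore has $|f_j(0)|$ bounded away from zero. A subsequence converges weakly, hence pointwise, to some $f\ne0$. Its entropy is finite by Fatou's lemma.

The function $\Theta(\zeta)=-|\zeta|^2\log|\zeta|^2$ satisfies $|\nabla\Theta(\zeta)|\le CN(|\zeta|)/|\zeta|$ on bounded sets. So, on bounded sets and for every $\epsilon>0$,
$$|\Theta(\zeta+\zeta')-\Theta(\zeta)|\le\epsilon N(|\zeta|)+C_\epsilon N(|\zeta'|).$$
The Brezis–Lieb lemma [BL, Theorem 2] now gives $\mathcal S(f_j)=\mathcal S(f)+\mathcal S(f_j-f)+o(1)$. With $m=\|f\|_\nu^2\in(0,1]$, (5.2) yields
$$S_*\ge S_*-m\log m-(1-m)\log(1-m).$$
Thus $m=1$, and $f$ is a minimizer.

Now let $f$ be any centered minimizer, so that equality holds in (5.2). Take the first variation along $f+\epsilon Tf$. This is legitimate by Lemma 5.1 and the bound on $\nabla\Theta$, and it gives
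$$\operatorname{Re}\int(Tf)\,\bar f\,(\log u_f+S_*)\,d\mu_\nu=0 .\tag{5.3}$$

Next replace $|f|^2$ by $e^{\epsilon\ell}|f|^2$, where $\ell$ is a real coordinate. The second derivatives of the left and right sides of (5.2) at $\epsilon=0$ are
$$-\int\ell^2|f|^2(\log u_f+2)\,d\mu_\nu\qquad\text{and}\qquad(S_*-1)\int\ell^2|f|^2d\mu_\nu .$$
Centering was used in the second expression. Summing over $\ell$ gives
$$\int|z|^2|f|^2(\log u_f+S_*+1)\,d\mu_\nu\le0 .$$
Subtracting (5.3) gives $\mathcal Q(f)\le0$. ∎

## 6. Case 2 of Theorem A, and Corollary D

The domains concerned consist of rectangular, symmetric or skew-symmetric matrices. In the first two cases $h(z,w)=\det(1-zw^*)$, and in the third $h$ is the square root of this determinant. We place $D$ as a corner in a larger domain $\tilde D$ of the same kind:

| $\tilde D$ | $\tilde r\theta$ | $\tilde n$ | $\tilde\gamma$ |
|---|---|---|---|
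| $r\times L$ matrices | $r$ | $L$ | $r+L$ |
| symmetric $L\times L$ matrices | $L/2$ | $(L+1)/2$ | $L+1$ |
| skew-symmetric $L\times L$ matrices, $L$ odd | $L-1$ | $L$ | $2L-2$ |

Let $\mathrm{pr}:\tilde D\to D$ be the projection onto the corner. Then $\tilde h(z,w)=h(\mathrm{pr}\,z,w)$ for $z\in\tilde D$ and $w\in D$. Hence $f\mapsto\tilde f=f\circ\mathrm{pr}$ sends reproducing kernels to reproducing kernels. It is therefore an isometry $\mathcal H_t(D)\to\mathcal H_t(\tilde D)$ for every $t>(\tilde r-1)\theta$.

Comparing the moments $\int f_1\bar f_2$ of polynomials gives, for $\kappa>\gamma-1$, the classical identities
$$\mathrm{pr}_*\tilde\sigma=\mu_\kappa\quad\text{if }\kappa=\tilde n,\qquad\mathrm{pr}_*\tilde\mu_\kappa=\mu_\kappa\quad\text{if }\kappa>\tilde\gamma-1 .\tag{6.1}$$
Comparing norms of point evaluations gives $\tilde h(z)\le h(\mathrm{pr}\,z)$. Consequently
$$\sup_{\tilde D}|\tilde f|^2\tilde h^\nu=\sup_Du_f .\tag{6.2}$$
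The function $u_f(z)=|\langle f,k_z^\nu\rangle|^2$ tends to zero at $\partial D$. So for a unit vector $f$, this supremum equals $1$ exactly when $f$ is a coherent state up to a phase.

*Proof of Theorem A, case 2.* The hypothesis on $\nu$ lets us choose $\tilde D\supset D$ with $\tilde n=\nu$ and $\tilde r\theta<\tilde n$. Let $f$ be a polynomial of norm one. Differentiating $\|f\|_t^2=\int|f|^2d\mu_t$ and using (6.1), we get
$$\mathcal S(f)-\mathcal S(1)=-\nu\,\frac\partial{\partial t}\Big|_{t=\nu}\|f\|_t^2-\operatorname{Ent}_{\mu_\nu}(|f|^2)=\tilde{\mathcal D}(\tilde f).$$
By Proposition 4.1 and (6.2),
$$\mathcal S(f)-\mathcal S(1)\ge c\,\big(1-\sup u_f\big)^2 .$$
By Lemma 5.1 this extends to all unit vectors of finite entropy. It gives both the inequality and its equality cases. ∎

*Proof of Corollary D.* Put $\kappa=q\nu/2$. In the three rows of the table, take respectively $L=\lceil\nu\rceil$, $L=\lceil2\nu\rceil-1$, and the odd number $L\in\{\nu,\nu+1\}$. Then $\tilde D\supset D$ and $\tilde r\theta\le\nu\le\tilde n$.

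We have $\kappa>\tilde\gamma-1$ whenever $q\ge4$. In the first row it is enough that $\kappa\ge\nu+r$. By (6.1), (1.1) and Theorem C (which is not needed if $\nu=\tilde n$),
$$\|f\|_{L^q(\mu_\kappa)}=\|\tilde f\|_{L^q(\tilde\mu_\kappa)}\le\|\tilde f\|_{H^{2\tilde n/\nu}}\le\|f\|_\nu .$$
For $SU(r,l)$ with $\kappa\in\mathbb N$, take $L=\kappa$ instead, and use Theorem C with the first identity in (6.1).

In either case, equality forces $\tilde f$ to be a multiple of a coherent state. By (6.2), so is $f$. The converse follows from invariance. ∎

## 7. Case 1 of Theorem A

The hypothesis is equivalent to
$$\nu-n\le4(\nu-\gamma),\tag{7.1}$$
and it implies $\nu>\gamma$. We will show that $\mathcal Q(f)>0$ for every nonconstant $f$ of finite entropy. We drop the subscript $\nu$ from $\mu,\tau,A,B$.

### 7.1. The gradient field of $\varphi$

Define the vector field $Y$ by $Y\chi=\langle\partial\chi,\partial\varphi\rangle_\omega$. In terms of the quadratic map $Q$ of the Jordan triple,
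$$Y=(z-Q(z)\bar z)\cdot\partial=\sum_kz_k\partial_k-\sum_k\bar z_k\xi_k .$$
Here $\xi_k=(Q(z)\bar{\mathbf e}_k)\cdot\partial$ is a holomorphic vector field, and $(\mathbf e_k)$ is the standard basis of $\mathbb C^d$.

By (2.2), integration by parts gives
$$\int Y\chi\,d\mu=\int(\nu|z|^2-d)\,\chi\,d\mu\qquad(\chi\in C^1(\overline D)).\tag{7.2}$$
There are no boundary terms, because $\omega$ is complete and the field $\chi h^\nu Y$ and its divergence are integrable.

For a polynomial $f$, it follows from (7.2) and (2.6) that
$$PYf=(\nu T-d)f,\qquad\langle Yf,f\rangle=(\nu-n)\langle A\rangle_f .\tag{7.3}$$
Another integration by parts, using $\Delta f=0$, gives
$$\int|\partial f|_\omega^2\,d\mu=\nu\langle Yf,f\rangle=\nu(\nu-n)\langle A\rangle_f .\tag{7.4}$$

We need the exact norm of the non-holomorphic part of $Yf$.

**Lemma 7.1.** *For a polynomial $f$, put $Rf=(1-P)Yf$. Then $\|Rf\|^2=\langle W\rangle_f$, where*
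$$W(\mathbf m)=\sum_ic_i\,\frac{n+x_i}{\nu+x_i}\,x_i^2\,\big(\tau(\mathbf m^i)-\tau(\mathbf m)\big).$$
*Moreover $W(0)=0$, and $W(\mathbf m)<(\nu-n)B(\mathbf m)$ for $\mathbf m\ne0$.*

*Proof.* The field $\xi_k-\bar\partial_k$ belongs to the complexified infinitesimal action of $G$. So it preserves $\iota$, and (2.1) gives $(\xi_k-\bar\partial_k)h=z_kh$. Put $X_k=\xi_k+\nu z_k$. For holomorphic polynomials $f,p$ and a polynomial $\chi(z,\bar z)$, we obtain
$$\int\Big[\big((\xi_k-\bar\partial_k)\chi\big)f\bar p+\chi\,(X_kf)\,\bar p-\chi f\,\overline{\partial_kp}\Big]d\mu=0 .\tag{7.5}$$

Taking $\chi=1$ shows that $X_k$ is the adjoint of $\partial_k$ in $\mathcal H_\nu$. In the Fock space that adjoint is $z_k$. So by (2.3), for $f\in\mathcal P_{\mathbf m}$ we have $X_kf=\sum_i(\nu+x_i)(z_kf)_{\mathbf m^i}$. That is,
$$\xi_kf=\sum_ix_i\,(z_kf)_{\mathbf m^i}.\tag{7.6}$$

Next take $\chi=|z|^2$. The symmetry $\langle Q(z)\bar{\mathbf e}_k,z\rangle=\langle Q(z)\bar z,\mathbf e_k\rangle$ gives $(\xi_k-\bar\partial_k)|z|^2=-Yz_k$. Hence (7.5) reads
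$$P\big((Yz_k)f\big)=[T,X_k]f .$$
Since $z_kYf=Y(z_kf)-(Yz_k)f$, formula (7.3) yields
$$P(z_kRf)=\nu[T,z_k]f-[T,X_k]f=-[T,\xi_k]f .$$
But $Rf=-(1-P)\sum_k\bar z_k\xi_kf$. Therefore
$$\|Rf\|^2=-\sum_k\langle z_kRf,\xi_kf\rangle=\sum_k\langle[T,\xi_k]f,\xi_kf\rangle .$$
For $f\in\mathcal P_{\mathbf m}$ this equals $W(\mathbf m)\|f\|^2$, by (7.6) and (2.5). Distinct $K$-types contribute orthogonally, because $R$ commutes with $K$.

The bound on $W$ follows from (2.8) and $n<\nu$. It is strict for $\mathbf m\ne0$, since then $c_1x_1^2>0$. ∎

### 7.2. Positivity of $\mathcal Q$

**Proposition 7.2.** *Under (7.1), every $f$ of finite entropy satisfies*
$$\nu\,\mathcal Q(f)\ge\big\langle(\nu-n)B-W\big\rangle_f .$$

*Proof.* By Lemma 5.1 and Fatou's lemma, we may assume that $f$ is a nonzero polynomial. Write $\log u_f=\psi-\nu\varphi$, where $\psi=\log|f|^2$.

*The terms without $\psi$.* For nonzero $p\in\mathcal P_{\mathbf m}$,
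$$\tau_\nu(\mathbf m)=\frac{\int|z|^2|p|^2e^{-\nu\varphi}d\iota}{\int|p|^2e^{-\nu\varphi}d\iota}.$$
Differentiating in $\nu$ and using Schur orthogonality gives
$$\int(|z|^2f-Tf)\,\bar f\,\varphi\,d\mu=-\langle\partial_\nu\tau\rangle_f .$$
So, by (2.6), the terms without $\psi$ contribute
$$\nu\langle\tau+\nu\,\partial_\nu\tau\rangle_f=\langle nA+(\nu-n)B\rangle_f$$
to $\nu\mathcal Q(f)$.

*The term with $\psi$.* By (7.3),
$$\nu(|z|^2f-Tf)=\big[(\nu|z|^2-d)f-Yf\big]+Rf .$$
Let $\psi_\epsilon=\log(|f|^2+\epsilon)$, so that $f\psi_\epsilon\to f\psi$ uniformly on $\overline D$. Apply (7.2) to $\chi=|f|^2\psi_\epsilon$. This gives
$$\int\big[(\nu|z|^2-d)f-Yf\big]\bar f\,\psi_\epsilon\,d\mu=\int\frac{|f|^2}{|f|^2+\epsilon}\,\bar f\,Yf\,d\mu\ \longrightarrow\ (\nu-n)\langle A\rangle_f .$$
Adding the contributions, we obtain the identity
$$\nu\,\mathcal Q(f)=\nu\langle A\rangle_f+(\nu-n)\langle B\rangle_f+\operatorname{Re}\langle Rf,f\psi\rangle .\tag{7.7}$$

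*The error term.* The domain $D$ is convex, and $d\mu=\alpha_\nu e^{-(\nu-\gamma)\varphi}dz$. Hörmander's estimate ([Hö]; see also [De, Ch. VIII, §6]) therefore states that
$$\|(1-P)\chi\|^2\le\frac1{\nu-\gamma}\int|\bar\partial\chi|_\omega^2\,d\mu\qquad(\chi\in C^\infty(\overline D)).$$
We apply it to $\chi=f\psi_\epsilon$, for which
$$\bar\partial(f\psi_\epsilon)=\frac{f^2}{|f|^2+\epsilon}\,\overline{\partial f}.$$
This form has length at most $|\partial f|_\omega$, whatever the zero set of $f$. Letting $\epsilon\to0$ and using (7.4) and (7.1),
$$\|(1-P)(f\psi)\|^2\le\frac{\nu(\nu-n)}{\nu-\gamma}\langle A\rangle_f\le4\nu\langle A\rangle_f .$$
Since $Rf\perp\mathcal H_\nu$, Lemma 7.1 now gives
$$|\langle Rf,f\psi\rangle|\le2\sqrt{\nu\langle A\rangle_f\,\langle W\rangle_f}\le\nu\langle A\rangle_f+\langle W\rangle_f .$$
Inserting this into (7.7) proves the proposition. ∎

*Proof of Theorem A, case 1.* Minimizers of $\mathcal S$ exist by Lemma 5.2. Take any minimizer $f$ and center it by Lemma 2.1. Then $\mathcal Q(f)\le0$ by Lemma 5.2. By Proposition 7.2 and the strict inequality in Lemma 7.1, $f_{\mathbf m}=0$ for every $\mathbf m\ne0$. So $f$ is constant.

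The minimizers are therefore exactly the images of the unimodular constants under the operators $U_g^\nu$. These are the coherent states. ∎
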